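\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thmA}{Theorem~\ref{thm:main}}
\newtheorem*{thmB}{Theorem~\ref{thm:converse}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title[Chirally cosmetic surgeries on asymmetric knots]{Chirally cosmetic surgeries on knots which have no symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

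\begin{abstract}
Let $K$ be a knot in $S^3$, and $K(r)$ the result of $r$--Dehn filling of its exterior. The chirally cosmetic surgery conjecture asserts that two distinct slopes never give orientation reversingly homeomorphic manifolds, unless $K$ is amphicheiral or a $(2,n)$--torus knot. We disprove this conjecture. For every positive integer $n$ and for $r=n$ or $1/n$, there are infinitely many hyperbolic knots $K$ with trivial symmetry group such that $K(r)\cong -K(-r)$. We also prove a converse: among slopes whose denominators exceed a universal constant, the pairs $\{1/n,-1/n\}$ are the only ones for which the conjecture fails on a hyperbolic knot. This determines, for such slopes, when two normal closures of slopes which are not related by an automorphism of a hyperbolic knot group can have isomorphic quotients.
\end{abstract}

\maketitle

{\renewcommand{\thefootnote}{}
\footnotetext{2020 \textit{Mathematics Subject Classification.} Primary 57K10, 57K32.
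\textit{Key words and phrases.} Dehn filling, chirally cosmetic surgery, knot group, peripheral Magnus property.}}

\section{Introduction}
\label{sec:intro}

Let $K$ be a nontrivial knot in $S^3$, with exterior $E(K)$ and group $G(K)$. A meridian $\mu$ and a preferred longitude $\lambda$ identify the slope $p\mu+q\lambda$ with $p/q\in\Q\cup\{\infty\}$. We write $K(r)$ for the $r$--Dehn filling of $E(K)$ and $\nc{r}\subset G(K)$ for the normal closure of the slope $r$, so that
\[
\pi_1(K(r))=G(K)/\nc{r}.
\]
The symbol $\cong$ between oriented manifolds stands for an orientation preserving homeomorphism, and $-Y$ is $Y$ with the opposite orientation.

Ito, Motegi and Teragaito \cite{IMT} proved that the subgroup $\nc{r}$ determines $r$; they call this the \textit{peripheral Magnus property}. If $K$ is prime and not amphicheiral, they showed further that no automorphism of $G(K)$ carries $\nc{r}$ to $\nc{r'}$ for $r\ne r'$. They also pointed out that, for the trefoil, the quotient $G(K)/\nc{r}$ does not determine $r$. The present article asks how far the quotient does determine the slope. A closed aspherical $3$--manifold is determined by its fundamental group up to orientation, so this is essentially the cosmetic surgery problem \cite[Problem~1.81]{Kirby}.

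\begin{definition}[\textbf{cosmetic slopes}]
Two distinct slopes $r,r'$ of $K$ are \textit{purely cosmetic} if $K(r)\cong K(r')$, and \textit{chirally cosmetic} if $K(r)\cong -K(r')$.
\end{definition}

Building on work of Ni and Wu \cite{NW}, Hanselman \cite{Han} proved that a purely cosmetic pair must be $\{\pm2\}$ or $\{\pm1/n\}$. A proof that no such pair exists has recently been announced \cite{OAI}; we do not use it. Chirally cosmetic pairs do exist, and two sources of them are classical.

\begin{itemize}
\item If $K$ is amphicheiral, then $K(r)\cong -K(-r)$ for all $r$.
\item Each $(2,n)$--torus knot has infinitely many chirally cosmetic pairs \cite{Mathieu,Rong}.
\end{itemize}

These have been expected to be the only examples; see Ichihara, Ito and Saito \cite{IIS1,IIS2}.

\begin{conjecture}[\textbf{chirally cosmetic surgery conjecture}]
\label{conj}
A knot in $S^3$ with a chirally cosmetic pair of slopes is amphicheiral or a $(2,n)$--torus knot.
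\end{conjecture}

Finite type invariants and Heegaard Floer homology confirm Conjecture~\ref{conj} for many knots \cite{IIS1,IIS2,Var}. Futer, Purcell and Schleimer \cite{FPS2} verified it for all hyperbolic knots with at most $15$ crossings. Our first result shows that it is false. A hyperbolic knot is \textit{asymmetric} if its complement has no isometry other than the identity, or equivalently, if every automorphism of $G(K)$ is inner. Such a knot is not amphicheiral.

\begin{theorem}
\label{thm:main}
Let $n$ be a positive integer, and let $r=n$ or $1/n$. Then there are infinitely many asymmetric hyperbolic knots $K$ in $S^3$ such that $K(r)$ is hyperbolic and $K(r)\cong -K(-r)$.
\end{theorem}

For the slopes $\pm1/n$, Proposition~\ref{prop:braid} gives a separate and shorter construction of counterexamples, from the powers of one explicit $3$--braid.

It is natural to ask why only the slopes $n$ and $1/n$ appear. For large denominators this is forced, and Conjecture~\ref{conj} holds for hyperbolic knots at all other slopes.

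\begin{theorem}
\label{thm:converse}
There is a universal constant $Q$ with the following property. Let $K$ be a hyperbolic knot, and let $r,r'\in\Q$ be chirally cosmetic slopes of $K$ whose denominators are at least $Q$. Then $r'=-r$, and either $K$ is amphicheiral or $r=\pm1/n$ for some integer $n$.
\end{theorem}

The point is that $Q$ does not depend on $K$. The bounds on cosmetic slopes in \cite{FPS1,FPS2} depend on the shortest geodesic in the knot complement, and Theorem~\ref{thm:main} shows that some such dependence is unavoidable there.

Together, the two theorems answer the question about quotients of knot groups for all slopes of large denominator.

\begin{corollary}
\label{cor:group}
Let $r,r'\in\Q$ be distinct slopes whose denominators are at least $Q$. The following are equivalent.
\begin{itemize}
\item[(i)] For some hyperbolic knot $K$, the groups $G(K)/\nc{r}$ and $G(K)/\nc{r'}$ are isomorphic, but no automorphism of $G(K)$ carries $\nc{r}$ to $\nc{r'}$.
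\item[(ii)] $\{r,r'\}=\{1/n,-1/n\}$ for some integer $n$.
\end{itemize}
\end{corollary}

Let us turn to the knot complement problem. Knots in $S^3$ are determined by their complements, with no condition on orientations \cite{GL}. For recent progress on the oriented version in other manifolds, see \cite{Lee}. The unoriented version fails already in homology spheres.

\begin{corollary}
\label{cor:complement}
There are hyperbolic integral homology spheres containing two knots which have homeomorphic exteriors, but which are not related by any homeomorphism of the ambient manifold. The common exterior can be taken to be that of a knot in $S^3$.
\end{corollary}

\begin{remark}
\begin{itemize}
\item[(i)] For one-cusped hyperbolic manifolds other than knot exteriors in $S^3$, chirally cosmetic pairs which do not come from a symmetry were found by Bleiler, Hodgson and Weeks \cite{BHW} and by Ichihara and Jong \cite{IJ}. A threefold rotation followed by a reflection already appears in \cite{IJ}, and our Lemma~\ref{lem:cyclic} is in the same spirit. Exchanging the components of a surgery link is also a standard way to produce knots with common surgeries; see \cite{KP}. Our task is to realize this mechanism in $S^3$ on knots without symmetry, and to prove that it is the only mechanism for large denominators.
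\item[(ii)] We do not compute $Q$, and Theorem~\ref{thm:converse} says nothing about satellite knots.
\end{itemize}
\end{remark}

\section{Cyclic symmetries and chirally cosmetic slopes}
\label{sec:cyclic}

If $s_1,\dots,s_k$ are slopes on distinct boundary tori of a $3$--manifold $N$, then $N(s_1,\dots,s_k)$ denotes the Dehn filling along them. The remaining boundary tori are left unfilled. The distance between slopes is denoted by $\Delta(\cdot,\cdot)$.

\begin{lemma}
\label{lem:cyclic}
Let $N$ be a compact oriented $3$--manifold bounded by tori $T_0,T_1,T_2$. Let $\theta$ be an orientation reversing homeomorphism of $N$ with $\theta(T_i)=T_{i+1}$, indices modulo $3$. For a slope $a$ on $T_0$, put $M=N(\theta a,\theta^2a)$. Then $M(a)\cong -M(\theta^3a)$.
\end{lemma}

\begin{proof}
The map $\theta$ sends the filling slopes $\{a,\theta a,\theta^2a\}$ of $M(a)$ to the filling slopes $\{\theta a,\theta^2a,\theta^3a\}$ of $M(\theta^3a)$, so it extends over the solid tori.
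\end{proof}

Note that $\theta^3$ need not extend to $M$, because it may move the slopes $\theta a$ and $\theta^2a$. Thus there is no reason for $M$ to be symmetric. We start from two models in which $M$ is a knot exterior.

\begin{example}[the model for $r=1/n$]
\label{ex:I}
On $S^3=\mathbb{R}^3\cup\{\infty\}$ let $\theta(x,y,z)=(-y,-z,-x)$. The ellipse $B_0=\{x^2+y^2/4=1,\ z=0\}$ and its images $B_i=\theta^iB_0$ form the Borromean rings. Let $N$ be their exterior, $\mu$ the meridian of $B_0$, and $a$ the slope $1/n$ of $B_0$. The slopes $\theta a,\theta^2a,\theta^3a$ are $-1/n,1/n,-1/n$ on $B_1,B_2,B_0$. Since $B_1\cup B_2$ is a trivial link, $N(\mu,\theta a,\theta^2a)=S^3$. All linking numbers vanish, so the surgery does not change the longitude of $B_0$.

The points with nontrivial stabilizer form the circle $\{x=y=z\}\cup\{\infty\}$, which links each $B_i$ once. Let $V_3\subset N$ be an invariant tubular neighborhood of this circle, and put $T_3=\partial V_3$ and $N^\circ=N-\operatorname{int}V_3$.
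\end{example}

\begin{example}[the model for $r=n$]
\label{ex:II}
Let $R\colon S^2\to S^2$ be the rotation through $2\pi/3$ about the poles followed by the reflection in the equator. Remove from $S^2$ three small open disks centered on the equator and permuted by $R$, and call the result $P$. On $N=P\times S^1$ let $\theta(u,z)=(Ru,e^{\pi i/3}z)$. Let $x_0,x_1,x_2$ be the oriented components of $\partial P$, and $y$ the fiber. Then $\theta x_i=-x_{i+1}$ and $\theta y=y$. On $T_0$ put $\mu=y$ and $a=x_0+ny$, so that
\[
\theta a=-x_1+ny,\qquad \theta^2a=x_2+ny,\qquad \theta^3a=-x_0+ny.
\]
The manifold $N(\mu)$ is a connected sum of two solid tori with meridians $y$. Hence $N(\mu,\theta a,\theta^2a)=S^3$. In the homology of $N(\theta a,\theta^2a)$ we have $x_0=-x_1-x_2=0$. So $x_0$ is the longitude, and $a,\theta^3a$ are the slopes $\pm n$. Here $\theta$ generates a free action, and we put $N^\circ=N$.
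\end{example}

In both models $\Gamma=\langle\theta\rangle$ has order $6$, and the following hold.

\begin{itemize}
\item[(M1)] $N(\mu,\theta a,\theta^2a)=S^3$ and $\theta^3\mu=\mu$. The slopes $a$ and $\theta^3a$ are the slopes $\pm r$ of the knot in $S^3$ with exterior $N(\theta a,\theta^2a)$.
\item[(M2)] $\Gamma$ acts freely on $N^\circ$. Each component $T_i$ of $\partial N^\circ$ contains a simple closed curve $\nu_i$, nonzero in $H_1(N^\circ)$, such that the curves $g\nu_i$ (for all $g\in\Gamma$ and all $i$) are pairwise disjoint. For $i\le2$ the slope of $\nu_i$ is $\theta^i\mu$, and $\nu_3$, if present, is a longitude of $V_3$.
\end{itemize}

For (M2), take generic meridians of the $B_i$ and a circle parallel to the axis in Example~\ref{ex:I}, and generic fibers in Example~\ref{ex:II}.

The knots in these models are amphicheiral, because the models have more symmetry than $\Gamma$. We remove the extra symmetry in Sections~\ref{sec:links} and \ref{sec:asymmetric}. Before that we give the explicit family, which is not used later.

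Consider the $3$--braid
\[
\beta=(\sigma_1\sigma_2^{-2}\sigma_1^4\ \sigma_2^{-1}\sigma_1^2\sigma_2^{-4})^3 .
\]
It is pure. Let $B_0\cup B_1\cup B_2$ be the closure of $\beta^m$, and $A$ the braid axis. Let $\theta$ be the rotation about $A$ by three syllables, followed by the reflection of the disk which exchanges $\sigma_1$ and $\sigma_2^{-1}$. This map reverses the orientation of $S^3$, preserves the oriented link, and permutes its components cyclically. It changes the sign of linking numbers, so these all vanish. Hence $B_1\cup B_2$ is the closure of the trivial $2$--braid. Let $K_{m,n}\subset S^3$ be the image of $B_0$ after $(-1/n)$--surgery on $B_1$ and $(1/n)$--surgery on $B_2$.

\begin{proposition}
\label{prop:braid}
For all $m,n\ge1$ we have $K_{m,n}(1/n)\cong-K_{m,n}(-1/n)$. For each $n$, the knot $K_{m,n}$ is hyperbolic and not amphicheiral when $m$ is sufficiently large.
\end{proposition}

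\begin{proof}
The first assertion is Lemma~\ref{lem:cyclic}. Let $W_m$ be the exterior of $B_0\cup B_1\cup B_2\cup A$. It is an $m$--fold cyclic cover of $W_1$, which is hyperbolic because $\beta$ is pseudo-Anosov. The manifold $E(K_{m,n})$ is an $m$--fold cover of the orbifold obtained from $W_1$ by filling along the slopes $\mp1/mn$ of $B_1,B_2$ and along $m$ times the meridian of $A$. For large $m$ this orbifold is hyperbolic \cite{Th,DM}. Its three cores have lengths $O(m^{-2}),O(m^{-2}),O(m^{-1})$ \cite{NZ}, and the lengths of its other primitive closed geodesics are bounded below. So $K_{m,n}$ is hyperbolic, and the three shortest geodesics in its complement are $A$ and the two surgery cores. Among them only $A$ is homologically nontrivial.

Suppose that $K_{m,n}$ is amphicheiral. We then obtain an orientation reversing isometry $f$ of $W_m$ which preserves the cusps of $A$ and $B_0$ and the set of filling slopes. For large $m$ the meridian is the unique shortest slope on the cusp of each $B_i$. So $f$ preserves meridians and extends to $S^3$. Since $f$ changes the sign of slopes, it exchanges $B_1$ and $B_2$. It preserves the linking number with $A$ up to sign, and hence the fibration of $W_m$ up to isotopy. Thus $f$ gives a mapping class of the thrice punctured disk which conjugates $\beta^m$ to $\beta^{\pm m}$ and transposes two punctures.

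These mapping classes, with orientation reversing ones included, form $\mathrm{PGL}_2(\Z)$. The axis of $\beta$ in the hyperbolic plane crosses the Farey tessellation in fans of sizes $\dots,1,2,4,1,2,4,\dots$. This sequence has least period three and differs from its reverse. So the stabilizer of the axis is generated by the class induced by $\theta$. It contains no element which transposes two punctures, a contradiction.
\end{proof}

\section{Invariant hyperbolic links in the models}
\label{sec:links}

In this section $N$ is either of the two models. We call a compact orientable $3$--manifold \textit{simple} if it is irreducible and boundary-irreducible, and all its incompressible annuli and tori are boundary-parallel. We use two existence theorems. In both, hyperbolic means of finite volume, with the boundary components of negative Euler characteristic totally geodesic. Orientable finite covers of such manifolds are simple.

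\begin{theorem}[Myers {\cite[Theorem~1.1]{Myers}}]
\label{thm:Myers}
Let $X$ be a compact connected $3$--manifold, possibly non-orientable. Let $J$ be a nonempty compact proper $1$--submanifold which meets every sphere in $\partial X$ at least twice and every projective plane in $\partial X$ at least once. Then $J$ is homotopic rel $\partial J$ to a $1$--submanifold with hyperbolic exterior.
\end{theorem}

\begin{theorem}[Kawauchi {\cite[Theorem~1.1]{Kaw}}]
\label{thm:Kawauchi}
Let $X$ be a compact connected oriented $3$--manifold with no sphere in its boundary, and $J$ a nonempty compact proper $1$--submanifold. There is a proper $1$--submanifold $J^*$ with $\partial J^*=\partial J$, whose components $c^*$ correspond to the components $c$ of $J$, such that:
\begin{itemize}
\item[(i)] the exterior of $J^*$ is hyperbolic, and it may be chosen to have trivial isometry group and arbitrarily large volume;
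\item[(ii)] for each $c$ there is a diffeomorphism of $X$, equal to the identity on $\partial X$, which carries the components of $J^*-c^*$ to the corresponding components of $J-c$.
\end{itemize}
\end{theorem}

We first find a handlebody in which any sufficiently complicated link gives hyperbolic fillings.

\begin{lemma}
\label{lem:handlebody}
There is a handlebody $H\subset N^\circ$ with the following properties.
\begin{itemize}
\item[(i)] The six translates $gH$ are disjoint, and $H\cap\partial N^\circ$ consists of annular neighborhoods of the curves $\nu_i$.
\item[(ii)] The map $H_1(H)\to H_1(N)$ is onto. Attaching $2$--handles to $H$ along $\nu_0,\nu_1,\nu_2$ gives a handlebody $\widehat H$ of positive genus.
\item[(iii)] If $D\subset\operatorname{int}H$ is a link with simple exterior in $H$, then the exteriors of $\Gamma D$ in $N(\theta a,\theta^2a)$ and in $N(a,\theta a,\theta^2a)$ are hyperbolic.
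\end{itemize}
\end{lemma}

\begin{proof}
Take a small ball $b$ in the interior of $N^\circ$. Choose an arc from $\partial b$ to each $\nu_i$, and arcs from $\partial b$ to itself which generate $H_1(N^\circ)$. By general position they project to disjoint arcs in $(N^\circ-\operatorname{int}\Gamma b)/\Gamma$. Apply Theorem~\ref{thm:Myers} there and lift the homotopy. We may then assume that the exterior of $\Gamma b$ and all translates of the arcs is simple. Let $H$ be a regular neighborhood of the union of $b$, the arcs and the curves $\nu_i$. Then (i) and (ii) hold, and the closure $E$ of $N^\circ-\Gamma H$ is simple.

We call the annuli $\Gamma H\cap\partial N^\circ$ \textit{caps}; each $T_i$ contains six of them. Let $\mathcal A=E\cap\partial N^\circ$ be the union of the complementary annuli. The rest of $\partial E$ consists of the surfaces $F_g=E\cap gH$, which are connected and have negative Euler characteristic. In particular $\partial E$ contains no torus.

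Let $Z$ be one of the two fillings in (iii). Write $Z=O\cup\Gamma H$, where $O=E\cup_{\mathcal A}V$. Here $V$ consists of the filling solid tori, the solid torus $V_3$ if present, and an outer collar of $T_0$ if $T_0$ is unfilled. No $\nu_i$ is a meridian of one of these solid tori, because $a\ne\mu$. So $\mathcal A$ is incompressible in $V$, and it is incompressible in $E$ by (M2). Hence $O$ is irreducible, and the components of $E$ and $V$ are $\pi_1$--injective in $O$.

\begin{claim}
\label{claim:O}
The boundary of $O$ is incompressible, and each incompressible torus in $O$ is parallel to a torus of $\partial Z$.
\end{claim}

\begin{proof}
Take a compressing disk for $\partial(\Gamma H)$ in $O$ which meets $\mathcal A$ minimally. Suppose that it misses $\mathcal A$. Then either it compresses $\partial E$, or its boundary is the core of a cap and is trivial in $V$. Both are impossible. So it meets $\mathcal A$ in spanning arcs. Consider an outermost subdisk. If this lies in $E$, its boundary crosses the core of an annulus of $\mathcal A$ exactly once, so it compresses $\partial E$. If it lies in $V$, then one cap is adjacent to both sides of an annulus of $\mathcal A$, whereas each torus has six caps. Thus there is no compressing disk.

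Next isotope an incompressible torus to meet $\mathcal A$ minimally. If the intersection is nonempty, the torus contains an incompressible annulus properly embedded in $E$. This is parallel to an annulus in $\partial E$, which cannot contain any $F_g$ and so lies in $\mathcal A$. This contradicts minimality. The torus therefore lies in $E$ or $V$, and the only possibility is the collar of $T_0$.
\end{proof}

The exterior of $\Gamma D$ in $Z$ is obtained by gluing six simple manifolds to $O$ along the incompressible closed surfaces $\partial(gH)$. So it is irreducible. An incompressible torus can be isotoped off these surfaces, since the simple pieces have no essential annuli. By Claim~\ref{claim:O} it is then boundary-parallel. The manifold has nonempty boundary and contains a closed incompressible surface of genus at least two, so it is not Seifert fibered. Thurston's hyperbolization theorem gives (iii).
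\end{proof}

Let $H[i]$ denote $H$ with a $2$--handle attached along $\nu_i$, for $i=0,1,2$.

\begin{lemma}
\label{lem:brunnian}
Let $C^+\cup C^-$ be a framed two-component link in $\operatorname{int}H$. There is a framed link $D^+\cup D^-$ in $\operatorname{int}H$ with simple exterior such that, for each $i=0,1,2$, some homeomorphism of $H[i]$ is the identity on the boundary and carries $D^\pm$ to $C^\pm$ with their framings.
\end{lemma}

\begin{proof}
Let $b_0,b_1,b_2\subset\widehat H$ be the cocores of the $2$--handles. Apply Theorem~\ref{thm:Kawauchi} to $J=b_0\cup b_1\cup b_2\cup C^+\cup C^-$ in $\widehat H$. Moving $J^*$ by the diffeomorphism associated with $C^+$, we may assume that $b_i^*=b_i$ for all $i$. The closed components $D^\pm$ of $J^*$ may then be taken in $H$, where they have simple exterior.

Embed $\widehat H$ in $S^3$, and frame $D^\pm$ so that it has the same self-linking number as $C^\pm$. Let $\phi_i$ be the diffeomorphism associated with $b_i$. It extends by the identity to $S^3$, so it preserves self-linking numbers. It therefore carries $D^\pm$ to $C^\pm$ with their framings. For $j\ne i$ it preserves $b_j$ and, for the same reason, the framing of $b_j$ rel endpoints. After an isotopy $\phi_i$ is the identity on the two $2$--handles with $j\neq i$, and it restricts to $H[i]$.
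\end{proof}

\section{Asymmetric knots with chirally cosmetic slopes}
\label{sec:asymmetric}

We keep the model $N$ and the handlebody $H$. For $g\in\Gamma$ put
\[
S_g=N(g^{-1}\mu,\ g^{-1}\theta a,\ g^{-1}\theta^2a),
\]
oriented as $N$ is. The map $g$ extends to a homeomorphism $S_g\to S_1=S^3$. For a framed knot $C\subset N$, let $f_g(C)\in\Z$ be its self-linking number in $S_g$. The self-linking number of $gC$ in $S_1$ is then $\pm f_g(C)$.

\begin{lemma}
\label{lem:C}
There is a framed knot $C\subset\operatorname{int}H$ such that
\begin{itemize}
\item[(i)] $f_g(C)>0$ for all $g\in\Gamma$, and $f_g(C)\ne f_1(C)$ for $g\ne1$;
\item[(ii)] the only periodic diffeomorphism of $S_1$ preserving $C$ is the identity.
\end{itemize}
\end{lemma}

\begin{proof}
For two disjoint curves in $N$, the linking numbers in $S_g$ and $S_1$ agree if either curve is null-homologous in $N$. Their difference is therefore a bilinear form on $H_1(N)$, and $f_g(C)-f_1(C)=\delta_g([C])$ for a quadratic form $\delta_g$.

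Let $g\ne1$. Since $a$, $\theta^3a$ and $\mu$ are distinct, $S_g$ and $S_1$ have different filling slopes on some torus $T_i$. In either filling, let $(m,\ell)$ be the oriented meridian--longitude pair on $T_i$. The curve $um+v\ell$, framed by $T_i$, has self-linking number $uv$. This quadratic form determines $m$ up to sign: its null lines are spanned by $m$ and $\ell$, and exchanging their roles changes its sign. Hence $\delta_g\ne0$.

Choose a class in $H_1(N)\cong\Z^3$ on which all five forms $\delta_g$ are nonzero. By Lemma~\ref{lem:handlebody}(ii) it is represented by a knot $C_0\subset H$. Theorem~\ref{thm:Kawauchi}, applied in $S^3$, gives an asymmetric hyperbolic knot $J$ whose exterior is not homeomorphic to a piece of the torus decomposition of the exterior of $C_0$ in $S_1$. Let $C$ be $C_0$ with $J$ tied in locally, with a large positive framing. Then (i) holds.

A periodic diffeomorphism of $(S_1,C)$ preserves a torus decomposition of the exterior of $C$ \cite{MS}, and hence its unique piece homeomorphic to $E(J)$. It acts trivially on $\pi_1(E(J))$ up to conjugation. By Borel's theorem \cite{CR} it is the identity on this piece, and so it is the identity everywhere.
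\end{proof}

Now we can prove the first main theorem.

\begin{thmA}
\textit{Let $n$ be a positive integer, and let $r=n$ or $1/n$. Then there are infinitely many asymmetric hyperbolic knots $K$ in $S^3$ such that $K(r)$ is hyperbolic and $K(r)\cong -K(-r)$.}
\end{thmA}

\begin{proof}
Take the model for $r$, and $C$ as in Lemma~\ref{lem:C}. Let $C^\pm$ be the boundary components of a thin annulus along $C$ which gives its framing, both framed by this annulus. Let $D=D^+\cup D^-$ be given by Lemma~\ref{lem:brunnian}. Write $(m^\pm,\ell^\pm)$ for the positively oriented pair consisting of the meridian and the framing of $D^\pm$.

For $j\ge1$, let $N_j$ be obtained from $N$ by surgery on the twelve-component link $\Gamma D$ along the slopes
\[
g(m^++j\ell^+),\qquad g(m^--j\ell^-)\qquad(g\in\Gamma).
\]
This set of slopes is invariant, so $\theta$ induces an orientation reversing homeomorphism of $N_j$.

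\begin{claim}
\label{claim:knot}
The manifold $N_j(\theta a,\theta^2a)$ is the exterior of a knot $K_j\subset S^3$ with meridian $\mu$, and $K_j(r)\cong-K_j(-r)$.
\end{claim}

\begin{proof}
Each $gH$ meets $T_0$ in one cap, whose core has slope $\mu$. In $S_1$ these six cores bound disjoint meridian disks of the solid torus attached to $T_0$. The union of $gH$ with the corresponding thickened disk is a copy of $H[i]$, where $gT_i=T_0$. The six copies are disjoint. By Lemma~\ref{lem:brunnian}, a homeomorphism of $S_1$ supported in them carries
\begin{equation}
\label{eq:links}
gD^\pm\ \text{ to }\ gC^\pm\ \text{ as framed knots, for all } g\in\Gamma.
\end{equation}
Each pair $gC^+\cup gC^-$ bounds an annulus, these annuli are disjoint, and the two surgery coefficients are $1/j$ and $-1/j$ with respect to the annulus. Such a surgery is an annulus twist and does not change the manifold; see \cite{Oso}. Thus $N_j(\mu,\theta a,\theta^2a)=S^3$.

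Lemma~\ref{lem:cyclic} gives $K_j(a)\cong-K_j(\theta^3a)$. Let $\lambda$ be the longitude in the model, so that $a$ and $\theta^3a$ are $p\mu\pm q\lambda$ with $pq\ne0$. The longitude of $K_j$ is $\lambda+i\mu$ for some $i$. Comparing the first homology of the two fillings, we get $|p-qi|=|p+qi|$. So $i=0$, and the two slopes are $\pm r$.
\end{proof}

Let $X$ be the exterior of $\Gamma D$ in $N(\theta a,\theta^2a)$. By Lemma~\ref{lem:handlebody}(iii), $X$ and $X(a)$ are hyperbolic. By the hyperbolic Dehn surgery theorem \cite{Th}, $K_j$ and $K_j(a)$ are hyperbolic for large $j$. Moreover the twelve cores are the twelve shortest primitive geodesics in the complement of $K_j$. Their lengths tend to zero, so infinitely many of the $K_j$ are distinct. It remains to prove the following.

\begin{claim}
The knot $K_j$ is asymmetric for large $j$.
\end{claim}

\begin{proof}
Assume that infinitely many $K_j$ have a nontrivial isometry. For large $j$ such an isometry permutes the cores, and it preserves the slope $\mu$ by \cite{GL}. By Mostow--Prasad rigidity it induces an isometry of $X$, which is nontrivial because the original one is not homotopic to the identity. The isometry group of $X$ is finite, so one isometry $f\ne\mathrm{id}$ of $X$ occurs for infinitely many $j$.

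On the cusp of a component $c$ of $\Gamma D$, the filling slope is $m_c+\varepsilon_cj\ell_c$. Here $(m_c,\ell_c)$ is the positively oriented meridian--framing pair, and $\varepsilon_c=\pm1$. If $f$ sends the cusp of $c$ to that of $c'$, then
\[
f_*(m_c+\varepsilon_cj\ell_c)=\pm(m_{c'}+\varepsilon_{c'}j\ell_{c'})
\]
holds with the same sign for infinitely many $j$. Hence, with that sign, $f_*m_c=\pm m_{c'}$ and $f_*(\varepsilon_c\ell_c)=\pm\varepsilon_{c'}\ell_{c'}$. Therefore $f$ extends to a periodic diffeomorphism of $S_1$ which preserves the framed link $\Gamma D$. If $f$ preserves orientation, then $\varepsilon_{c'}=\varepsilon_c$.

By \eqref{eq:links}, the self-linking number of $gD^\pm$ in $S_1$ has absolute value $f_g(C)$. So Lemma~\ref{lem:C}(i) shows that $f$ preserves $D^+\cup D^-$. Both components have the same nonzero self-linking number, so $f$ preserves orientation. They have opposite signs $\varepsilon_c$, so $f(D^+)=D^+$. But $D^+$ has the knot type of $C$ in $S_1$, and Lemma~\ref{lem:C}(ii) gives $f=\mathrm{id}$. This is a contradiction.
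\end{proof}

Theorem~\ref{thm:main} follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:complement}]
Take $K$ as in Theorem~\ref{thm:main} for $r=1/n$. The hyperbolic homology sphere $K(1/n)\cong-K(-1/n)$ contains the cores of both fillings, and each has exterior $E(K)$. A homeomorphism relating them would give a self-homeomorphism of $E(K)$ sending the slope $1/n$ to $-1/n$. This is impossible, as $K$ is asymmetric.
\end{proof}

\section{Cosmetic slopes of large denominator come from cyclic symmetries}
\label{sec:chain}

The goal of this section is a converse to Lemma~\ref{lem:cyclic}.

\begin{proposition}
\label{prop:cycle}
There is a universal constant $Q\ge49$ with the following property. Let $K$ be a hyperbolic knot, and let $a,a'$ be distinct slopes with $\Delta(a,\mu),\Delta(a',\mu)\ge Q$ such that $K(a)$ and $K(a')$ are homeomorphic. Then there are a hyperbolic manifold $N$ with $k\ge1$ cusps, an isometry $\theta$ permuting the cusps cyclically, and an identification of $\partial E(K)$ with one of the cusp tori, such that
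\[
E(K)=N(\theta a,\theta^2a,\dots,\theta^{k-1}a)\qquad\text{and}\qquad\theta^ka=a'.
\]
Moreover, in $N$ the slope $a$ is longer than $\mu$.
\end{proposition}

An isometry between two long fillings sends the core of one to a short geodesic in the other \cite{BHW,FPS1}. When this geodesic is not the other core, we drill it out and repeat. The difficulty is that the slopes might become short after many steps. The $S^3$--filling prevents this.

In this section hyperbolic manifolds are orientable and have finite volume. The \textit{normalized length} $L(s)$ of a slope $s$ is its length on the cusp torus, rescaled to have area one. Thus $L(s)L(s')\ge\Delta(s,s')$. We use the following facts.

\begin{itemize}
\item[(F1)] Suppose that some cusps of $N$ are filled along slopes with $L\ge7$. Then the result is hyperbolic, and its volume is at least a universal positive constant times the number of cusps of $N$.
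\item[(F2)] For each $\epsilon>0$ there is $L_*$ such that filling one cusp along a slope with $L\ge L_*$ gives a hyperbolic manifold in which the core is a geodesic of length less than $\epsilon$.
\item[(F3)] For each $L_*$ there is $\epsilon>0$ such that, if a geodesic link has total length less than $2\epsilon$, then its exterior is hyperbolic and each of its meridians has $L\ge L_*$.
\item[(F4)] There are universal constants $\epsilon_0>0$ and $\kappa\ge1$ such that drilling a geodesic of length less than $\epsilon_0$ changes the normalized length of each slope on the original cusps by a factor at most $\kappa$.
\end{itemize}

For (F1), choose the cusp neighborhoods on which the shortest slope has length one. They have disjoint interiors and boundary area at least $\sqrt3/2$. So a slope with $L\ge7$ has length greater than $6.5>2\pi$, and \cite[Theorem~1.1]{FKP} applies. Facts (F2) and (F3) are due to Hodgson and Kerckhoff \cite{HK}; see \cite[Theorem~5.17, Corollary~6.13]{FPS1}. Fact (F4) follows from the drilling theorem \cite[Theorem~6.2]{BB}, since a $J$--bilipschitz map between cusps changes normalized lengths by a factor at most $J^2$; see also \cite{Pur}.

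Let $L_0$ be given by (F2) for $\epsilon_0$. Let $\epsilon_1$ be given by (F3) for $L_0$, and take it smaller than the Margulis constant. Let $L_1$ be given by (F2) for $\epsilon_1$. Put $Q=7\max\{L_1,7\kappa\}$.

\begin{proof}[Proof of Proposition~\ref{prop:cycle}]
A \textit{chain of length $t$} consists of a hyperbolic manifold $N$ with cusp tori $U_0,\dots,U_t$, slopes $\mu_i,a_i,a_i'$ on each $U_i$, and a homeomorphism $s\colon N(a_0)\to N(a_t')$, subject to three conditions.
\begin{itemize}
\item[(C1)] For each $i$ there is a homeomorphism from $N(a_0,\dots,a_{i-1},a'_{i+1},\dots,a'_t)$ to $E(K)$ which sends $(\mu_i,a_i,a_i')$ to $(\mu,a,a')$.
\item[(C2)] For $0\le i<t$, the map $s$ sends $U_{i+1}$ to $U_i$ and $(\mu_{i+1},a_{i+1},a'_{i+1})$ to $(\mu_i,a_i,a_i')$.
\item[(C3)] $L(a_i)\ge7$ and $L(a'_i)\ge7$ for all $i$.
\end{itemize}

In a chain, $N(a_0,\dots,a_{i-1},\mu_i,a'_{i+1},\dots,a'_t)=S^3$. By (C3) and (F1) we must have $L(\mu_i)<7$. Hence (C3) improves itself to
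\begin{equation}
\label{eq:long}
L(a_i)>Q/7,\qquad L(a'_i)>Q/7\qquad(0\le i\le t).
\end{equation}
The same argument in $E(K)$ shows that $E(K)$, with a homeomorphism $K(a)\to K(a')$, is a chain of length $0$. By (C1) and (F1), the length of a chain is bounded in terms of the volume of $E(K)$. So we may take a chain of maximal length $t$.

By \eqref{eq:long} and (F2), the cores $\gamma\subset N(a_0)$ and $\gamma'\subset N(a'_t)$ are geodesics of length less than $\epsilon_1$. By Mostow--Prasad rigidity we may assume that $s$ is an isometry.

\begin{claim}
$s(\gamma)=\gamma'$.
\end{claim}

\begin{proof}
Otherwise the two geodesics are disjoint, by the Margulis lemma. Let $N^+$ be the exterior of $s(\gamma)\cup\gamma'$ in $N(a_t')$, which is hyperbolic by (F3). Its cusp tori are $U_0,\dots,U_t$ and a new torus $U_{-1}$ around $s(\gamma)$. Define the slopes $\mu_{-1},a_{-1},a'_{-1}$ on $U_{-1}$ as the images of $\mu_0,a_0,a_0'$ under $s$. Then $N^+(a_{-1})=N$. Since $N$ is also the exterior of $\gamma$ in $N(a_0)$, the map $s$ restricts to a homeomorphism
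\[
s^+\colon N^+(a_{-1})=N\longrightarrow N^+(a'_t).
\]
We check that this is a chain, indexed by $-1,0,\dots,t$.

Condition (C2) holds by construction. For $i\ge0$, condition (C1) follows from $N^+(a_{-1})=N$. For $i=-1$, the map $s^+$ identifies $N(a'_1,\dots,a'_t)$ with $N^+(a'_0,\dots,a'_t)$, so (C1) follows from the case $i=0$ for $N$.

By (F3), the slopes $a_{-1}$ and $a'_t$ have normalized length at least $L_0$ in $N^+$. By (F2), $N^+$ is obtained from $N^+(a_{-1})=N$ by drilling a geodesic of length less than $\epsilon_0$. So (F4) and \eqref{eq:long} show that $a_i$ and $a'_i$ have normalized length at least $Q/7\kappa\ge7$ in $N^+$ for $0\le i\le t$. The same argument applied to $N^+(a_t')$, which $s^+$ identifies with $N$, covers $i=-1$. Thus (C3) holds, contrary to the maximality of $t$.
\end{proof}

Therefore $s$ restricts to a self-homeomorphism of $N$, which we replace by a homotopic isometry $\theta$. It sends $U_0$ to $U_t$ and $a_0$ to $a_t'$. By (C2), $\theta^ia_0=a'_{t+1-i}$ for $1\le i\le t+1$. The proposition follows with $k=t+1$ from (C1) for $i=0$, together with $L(\mu_0)<7\le L(a_0)$.
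\end{proof}

\section{Chirally cosmetic slopes of large denominator}
\label{sec:converse}

We first record what we need from Heegaard Floer homology. Arguments of this kind go back to \cite[Section~9]{OS2}; compare \cite{Var}. Let $\Delta_K$ be the symmetrized Alexander polynomial.

\begin{lemma}
\label{lem:floer}
Let $r,r'\in\Q$ be chirally cosmetic slopes of a hyperbolic knot $K$.
\begin{itemize}
\item[(i)] If $rr'>0$, then $|r|,|r'|\ge3$ and $\Delta_K''(1)\ne0$.
\item[(ii)] If $r=1/q$ and $r'=1/q'$ with $q,q'\in\Z$, then $q'=-q$.
\end{itemize}
\end{lemma}

\begin{proof}
After mirroring $K$ if necessary, \cite[Proposition~9.6]{OS2} provides integers $\nu\ge0$ and $e\ge0$ such that, for $q>0$,
\[
\operatorname{rank}\widehat{HF}(K(p/q))=
\begin{cases}
|p|+qe&\text{if }\nu=0,\\
p+2\max\{0,(2\nu-1)q-p\}+qe&\text{if }\nu>0.
\end{cases}
\]
A hyperbolic knot with an L-space surgery has genus at least two \cite{Ghi}, and its L-space slopes have absolute value at least $2g(K)-1\ge3$ \cite[Corollary~1.4]{OS2}. In particular $K(1)$ is not an L-space, so $e>0$ if $\nu\le1$.

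(i) The slopes have the same numerator $p$. For fixed $p$, the rank can take the same value at two values of $q>0$ only if it equals $|p|$ at both. So $r$ and $r'$ are L-space slopes. By \cite{OS1} the nonzero coefficients of $\Delta_K$ are alternately $1$ and $-1$. Thus $\Delta_K''(1)=2(n_1^2-n_2^2+\cdots)>0$, where $n_1>n_2>\cdots$ are the positive exponents.

(ii) By (i) the slopes are $1/u$ and $-1/v$ with $u,v>0$. If $\nu=0$, equality of the ranks gives $ue=ve$, so $u=v$. If $\nu>0$, it gives $(u-v)(4\nu-2+e)=2$. This is impossible, since $4\nu-2+e\ge3$.
\end{proof}

\begin{thmB}
\textit{There is a universal constant $Q$ with the following property. Let $K$ be a hyperbolic knot, and let $r,r'\in\Q$ be chirally cosmetic slopes of $K$ whose denominators are at least $Q$. Then $r'=-r$, and either $K$ is amphicheiral or $r=\pm1/n$ for some integer $n$.}
\end{thmB}

\begin{proof}
Let $Q$ be as in Proposition~\ref{prop:cycle}. Represent the slopes by $a=p\mu+q\lambda$ and $a'=p\mu+q'\lambda$, where $p=|H_1(K(r))|>0$ and $|q|,|q'|\ge Q$. Take $N$, $\theta$ and $k$ from the proposition, and let $T$ be the cusp torus $\partial E(K)$. Since $N$ is the exterior of a link in $S^3$, the group $\Lambda=H_1(N)$ is free abelian, with the basis of meridians
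\begin{equation}
\label{eq:basis}
\mu,\ \theta a,\ \dots,\ \theta^{k-1}a.
\end{equation}
Let $\rho$ be the action of $\theta^k$ on $H_1(T)$. It has finite order and $\rho a=\pm a'$, so $\rho\ne\pm1$. Hence $\rho$ is a rotation of order $3$, $4$ or $6$, or a reflection.

\medskip
\noindent\textbf{Case 1.} $\rho$ is a rotation.

We show that this case does not occur. The ring $\mathcal O=\Z[\rho]$ is the ring of Gaussian or Eisenstein integers, and $H_1(T)=\mathcal O w$, where $w$ is a shortest slope. Write $a=\alpha w$. Since $a$ is longer than $\mu$, the element $\alpha$ is not a unit.

The group $\Lambda$ is generated by the homology of the cusps. So $\theta^k$ makes it a torsion-free $\mathcal O$--module, isomorphic to $\mathcal O^{k/2}$, and $\Lambda=\Z[\theta]w$. By the Cayley--Hamilton theorem, $w,\theta w,\dots,\theta^{k-1}w$ generate $\Lambda$. Therefore
\[
\Z/p\cong H_1(K(r))=\Lambda/\langle a,\theta a,\dots,\theta^{k-1}a\rangle=\Lambda/\alpha\Lambda\cong(\mathcal O/\alpha)^{k/2}.
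\]
This group is cyclic, so $k=2$.

Now $\theta$ acts on $\Lambda\cong\Z^2$ with finite order, and $\theta^2\ne\pm1$. Hence $\rho$ has order $3$, and $\theta=\pm\theta^4$ on $\Lambda$. It follows that $\Lambda=\Z[\theta^2]w$, so $H_1(T)\to\Lambda$ is an isomorphism. The longitude generates the kernel of $H_1(T)\to\Lambda/\langle\theta a\rangle$. Thus $\lambda=\pm\rho^2a$, and $\rho$ permutes the three slopes cyclically:
\[
a\mapsto a'\mapsto\lambda\mapsto a.
\]
In particular $p=\Delta(\lambda,a)=\Delta(a,a')=p|q-q'|$. So $|q-q'|=1$, and $q,q'$ have the same sign.

Let $\mathcal L(x,y)$ be $T\times[0,1]$ filled along $x$ at one end and along $y$ at the other. The surgeries on the unknot $U$ are $U(r)=\mathcal L(\lambda,a)$ and $U(r')=\mathcal L(\lambda,a')$. Applying $\rho^2$ gives $U(r)\cong\mathcal L(a',\lambda)=-U(r')$. The Casson--Walker invariant $\lambda_W$ changes sign with orientation and satisfies \cite{Walker}
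\[
\lambda_W(K(p/q))=\lambda_W(U(p/q))+\frac qp\,\Delta_K''(1).
\]
Adding the formulas for $r$ and $r'$, we obtain $(q+q')\Delta_K''(1)=0$. This contradicts Lemma~\ref{lem:floer}(i).

\medskip
\noindent\textbf{Case 2.} $\rho$ is a reflection.

Here $\theta$ reverses orientation and $k$ is odd. If $k=1$, then $\theta$ is a homeomorphism of $E(K)$, and it preserves the meridian \cite{GL}. So $K$ is amphicheiral and $r'=-r$. We now assume $k\ge3$.

Choose $\rho'=\pm\rho$ with $\rho'a=a'$. Then $\rho'$ negates $a-a'$, so $\rho'\lambda=-\lambda$ and $\rho'\mu=\mu+j\lambda$ for some integer $j$. The equation $\rho'a=a'$ gives $q+q'=pj$, that is, $1/r+1/r'=j$. If $r$ and $r'$ had the same sign, then Lemma~\ref{lem:floer}(i) would give $0<|j|\le2/3$. So they have opposite signs. Let $\xi$ be the primitive class in the direction of $2\mu+j\lambda$, which is fixed by $\rho'$. Then
\[
\Delta(a,\lambda)=p,\qquad\Delta(a,\xi)\ge|q-q'|/2>1.
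\]

Let $\Lambda_\lambda$ and $\Lambda_\xi$ be the subgroups of $\Lambda$ generated by the classes $\theta^i\lambda$ and by the classes $\theta^i\xi$, respectively. They lie in the two different eigenspaces of the involution $\theta^k$, so their ranks add up to at most $k$.

Take a prime $\ell$ dividing $\Delta(a,\xi)$. Modulo $\ell$, the class $a$ is a multiple of $\xi$. By \eqref{eq:basis}, the classes $\theta a,\dots,\theta^{k-1}a$ are independent in $\Lambda/\ell\Lambda$. Hence $\Lambda_\xi$ has rank at least $k-1$. If $p>1$, the same argument shows that $\Lambda_\lambda$ has rank at least $k-1$. Then $2(k-1)\le k$, contrary to $k\ge3$. So $p=1$, and Lemma~\ref{lem:floer}(ii) gives $r'=-r$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:group}]
Assume (ii), and take $K$ from Theorem~\ref{thm:main}. The two quotients are isomorphic. Every automorphism of $G(K)$ is inner, and $\nc{r}\ne\nc{r'}$ by the peripheral Magnus property \cite[Theorem~1.2]{IMT}. So (i) holds.

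Assume (i). By (F1) the meridian has normalized length less than $7$. So $r$ and $r'$ have normalized length greater than $7$, and both fillings are hyperbolic. By Mostow rigidity they are homeomorphic. If $K(r)\cong K(r')$, then (ii) follows from \cite{Han}. Otherwise Theorem~\ref{thm:converse} gives $r'=-r$. The knot is not amphicheiral, since an orientation reversing symmetry would carry $\nc{r}$ to $\nc{-r}$. Hence (ii) holds.
\end{proof}

Theorems~\ref{thm:main} and \ref{thm:converse} leave the slopes of small denominator undecided, apart from those of the forms $n$ and $1/n$.

\begin{question}
Let $K$ be a hyperbolic knot which is not amphicheiral. Is every chirally cosmetic pair of slopes of $K$ of the form $\{n,-n\}$ or $\{1/n,-1/n\}$?
\end{question}

\end{document}
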